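\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
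\title{Toric periods in Kummer families and Kubota's Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67 (Primary); 11G40, 11F27 (Secondary)}
\keywords{CM points, toric periods, ring class characters, metaplectic groups}

\begin{abstract}
Let $n\geqslant 3$ be odd, and let $F$ be a totally real field such that $K=F(\mu_n)$ is quadratic over $F$. Each $a\in F^\times$ defines a ring class character $\chi_a$ of $K$ of order dividing $n$. The $\chi_a$-twisted sum of a quaternionic modular form over CM points is a square root of a central $L$-value.

We normalize these square roots, and prove that their Dirichlet series in $a$ is a period of an Eisenstein series on the $n$-fold cover of $\GL_2$ over $K$. It follows that their smoothed sum up to $X$ is $cX^{1+1/n}+O(X^{1+\varepsilon})$, where the error term corresponds to square-root cancellation. The constant $c$ vanishes in the indefinite case. In the definite case we show that it is nonzero for infinitely many newforms.
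\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Square roots of central values}

Let $K/F$ be a CM extension, and let $\varphi$ be an eigenform on a quaternion algebra over $F$ containing $K$. By Waldspurger's formula \cite{Wal}, the sum of $\varphi$ over an orbit of CM points, twisted by a character of $K$, is a square root of a central Rankin--Selberg $L$-value. These sums are the analytic objects of anticyclotomic Iwasawa theory. On definite algebras they give the theta elements of Bertolini--Darmon \cite{BD}, and on modular and Shimura curves they give the $p$-adic $L$-functions of Bertolini--Darmon--Prasanna \cite{BDP}.

Much is known about their $p$-adic size. Burungale--Castella--Kim \cite{BCK} used the indivisibility of certain theta elements to prove Perrin-Riou's Heegner point main conjecture under mild hypotheses. Later developments include \cite{BCS} and \cite{CS}, and the full Birch--Swinnerton-Dyer formula for elliptic curves over $\bQ$ of Selmer corank at most one has been announced in \cite{OA}. Results of this type determine a square root only up to a unit or a sign. They do not say how the square roots attached to characters of coprime conductors are related to one another.

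When the quadratic field varies, such a relation is classical: the square roots are the Fourier coefficients of a modular form of half-integral weight (Gross \cite{Gro87}, and Gross--Kohnen--Zagier \cite{GKZ} for Heegner points). Suzuki--Wakatsuki \cite{SW} studied Dirichlet series of toric periods over varying quadratic fields by means of prehomogeneous zeta functions. For twists of higher order, Dirichlet series of $\GL_2$ $L$-values have been continued in the cubic case by Brubaker--Friedberg--Hoffstein \cite{BFH}, but we know of no generating series for their square roots.

This paper constructs such a series for ring class characters of every odd order.

\subsection{Statement of the main results}

Fix an odd integer $n\geqslant 3$ and a totally real field $F$ such that
\begin{equation}\label{eq:Kum}
\text{$K=F(\mu_n)$ is a quadratic extension of $F$.}\tag{Kum}
\end{equation}
Examples are $F=\bQ$ with $n=3$, and $F=\bQ(\mu_n)^+$ for any $n$. For $a\in F^\times$, let $\chi_a$ be the character of $K^\times\backslash\bA_K^\times$ attached to $K(\sqrt[n]{a})/K$ by the $n$-th Hilbert symbol. It is trivial on $\bA_F^\times$.

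Let
\[
B=K\oplus Kj,\qquad j^2=-b,\qquad jt=\bar tj\quad(t\in K)
\]
be a quaternion division algebra, with $b\in\cO_F$. Put $R=\cO_K\oplus\cO_Kj$, and let $\Sigma$ be the set of real places at which $B$ splits. Fix a finite set $S$ of primes of $F$, containing the divisors of $2nb$ and large enough in the sense of \S\ref{sec:periods}. We consider the following data:
\begin{itemize}
\item An automorphic form $\varphi$ on $B^\times\bA_F^\times\backslash B_\bA^\times$, right invariant under $R_v^\times$ for finite $v\notin S$ and under $B_v^\times$ for real $v\notin\Sigma$. At each $v\in\Sigma$ it generates the discrete series of even weight $k_v\geqslant2$, and $t\in K_v^\times$ acts on it by $(t/|t|)^{k_v}$. We set $k_v=0$ for real $v\notin\Sigma$.
\item A Hecke character $\eta$ of $K$, trivial on $\bA_F^\times$ and unramified outside $S$, with $\eta_v(t)=(\bar t/|t|)^{k_v}$ for $v\mid\infty$.
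\item An element $a_0\in F^\times$, and a sufficiently divisible ideal $\fM$ of $\cO_F$ with support $S$.
\end{itemize}

Let $\cA$ be the set of $a\in F^\times$ that are integral outside $S$ and satisfy $a/a_0\equiv1\pmod\fM$, taken modulo units congruent to $1$ modulo $\fM$. Write $\fa$ for the prime-to-$S$ part of $(a)$. In \S\ref{sec:periods} we single out a CM point $\gamma_a$ of conductor $\fa$, and put
\[
P(a)=h(\fa)\int_{K^\times\bA_F^\times\backslash\bA_K^\times}\eta\chi_a(t)\,\varphi(t\gamma_a)\,dt .
\]
Here $dt$ has total mass one, and $h(\fa)$ is the index of $(\widehat\cO_F+\fa\widehat\cO_K)^\times$ in $\widehat\cO_K^\times$. Thus $P(a)$ is a normalized twisted sum of $\varphi$ over the orbit of $\gamma_a$.

\begin{ThmA}
The Dirichlet series
\[
D(s)=\sum_{a\in\cA}P(a)\,\Nm\fa^{-s}\qquad(\re s>2)
\]
extends meromorphically to $\bC$. It is holomorphic for $\re s>1$, except for at most a simple pole at $s=1+1/n$. Let $\rho=\rho(\varphi,\eta,a_0,\fM)$ be the residue there. Then:
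\begin{itemize}
\item[(i)] For every $W\in C_c^\infty(\bR_{>0})$ and every $\varepsilon>0$,
\[
\sum_{a\in\cA}P(a)\,W(\Nm\fa/X)=\rho\,X^{1+1/n}\int_0^\infty W(x)x^{1/n}\,dx+O(X^{1+\varepsilon})\qquad(X\to\infty).
\]
\item[(ii)] If $\Sigma\neq\emptyset$, then $\rho=0$.
\end{itemize}
\end{ThmA}

More precisely, up to an elementary factor, $D(s)$ is the integral of $\varphi$ against one of Kubota's Eisenstein series on the $n$-fold cover of $\GL_2(\bA_K)$. See Proposition~\ref{prop:unfold}.

\begin{rem}
Suppose that $\varphi$ is a pure tensor in an infinite-dimensional automorphic representation $\pi$. For squarefree $\fa$, Waldspurger's formula and the local calculations of \cite{CST} give
\[
|P(a)|^2=C\cdot\Nm\fa\cdot L(\tfrac12,\pi_K\otimes\eta\chi_a),
\]
with $C\geqslant0$ independent of $a$. The sum in (i) therefore has about $X$ terms of expected size $X^{1/2+o(1)}$. Applying the Lindel\"of hypothesis to each term would give only $O(X^{3/2+\varepsilon})$, while the error term in (i) is that of square-root cancellation. This remark is not used in the proofs.
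\end{rem}

When $\rho\neq0$ the square roots are biased, in the same way as the cubic Gauss sums in Patterson's work \cite{Pat}. Our second result shows that this happens for cusp forms.

\begin{ThmB}
Assume that $B$ is totally definite and ramified at some finite place. Then there are infinitely many infinite-dimensional automorphic representations $\pi$ of $B_\bA^\times/\bA_F^\times$, trivial at infinity and unramified outside $S$, such that
\[
\rho(\varphi,\eta,a_0,\fM)\neq0
\]
for some $\varphi\in\pi$ and some $(\eta,a_0,\fM)$.
\end{ThmB}

Under the Jacquet--Langlands correspondence, these $\pi$ are Hilbert newforms of parallel weight two and trivial character.

\begin{rem}
These theorems are more modest than the main conjectures recalled above. They do not imply them, and they give no new case of the Birch--Swinnerton-Dyer conjecture. We also do not decide whether $\rho\neq0$ for a given elliptic curve. For $n=3$, the residue is a period of the cubic theta function, of the kind studied by Cai, Fan and She under the name of co-periods. Its split analogue was related to $L(\frac12,\pi,\mathrm{Sym}^3)$ by Ginzburg--Jiang--Rallis \cite{GJR}. We expect the same $L$-value to govern $\rho$, but we do not prove this.
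\end{rem}

\subsection{Outline of the proofs}

By \eqref{eq:Kum}, complex conjugation inverts $\mu_n$. Since $n$ is odd, this gives a canonical splitting of the metaplectic cover of $\GL_2(\bA_K)=(B\otimes_F\bA_K)^\times$ over $B_\bA^\times$. A metaplectic Eisenstein series can therefore be integrated against $\varphi$.

We unfold the integral in the way that is standard for Galois periods of Eisenstein series; see Jacquet--Lapid--Rogawski \cite{JLR}. On the linear group this produces a single toric period times an Euler product. On the cover the diagonal torus is no longer commutative, and the commutator of $\diag(t,\bar t)$ with $\diag(a,1)$ is $\chi_a(t)$. As a result, the CM points of conductor $\fa$ appear twisted by $\chi_a$. Theorem~A then follows from the work of Kubota \cite{Kub} and Kazhdan--Patterson \cite{KP}.

For Theorem~B, the constant function $\varphi=1$ shows that the residue of the Eisenstein series does not vanish on $B_\bA^\times$. If its translates involved only finitely many $\pi$, it would have an extra invariance at a ramified prime of $B$. A mixing argument rules this out.

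\section{Toric periods}\label{sec:periods}

\subsection{Hilbert symbols}

We regard $\mu_n\subset K$ as a subgroup of $\bC^\times$ through a fixed embedding. For a finite place $v$ of $F$, put $K_v=K\otimes_FF_v$. Let $(x,y)_v$ be the product over $w\mid v$ of the $n$-th Hilbert symbols of $K_w$. For finite ideles put $(x,y)=\prod_v(x,y)_v$, so that $\chi_a(t)=(a,t)$. The symbols at the complex places are trivial.

The Hilbert symbol is Galois equivariant and conjugation inverts $\mu_n$. Hence
\begin{equation}\label{eq:conj}
(\bar x,\bar y)_v=(x,y)_v^{-1}.
\end{equation}
As $n$ is odd, it follows that
\begin{equation}\label{eq:isotropic}
(x,y)_v=1\quad\text{and}\quad(x,\bar t)_v=(x,t)_v^{-1}\qquad(x,y\in F_v^\times,\ t\in K_v^\times).
\end{equation}
Also $(x,y)_v=1$ when $x,y$ are units and $v\nmid n$.

By Chevalley's theorem \cite{Che}, there is an ideal of $\cO_F$ such that every unit of $K$ congruent to $1$ modulo it is an $n$-th power. We require that $S$ contain the support of such an ideal and generate the class group of $F$. We then take $\fM$ so divisible that:
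\begin{itemize}
\item[(M1)] every unit of $K$ congruent to $1$ modulo $\fM$ is an $n$-th power, and $1$ is the only root of unity of $K$ in this congruence class;
\item[(M2)] the group $\cU_1=\{u\in\widehat\cO_K^\times:u\equiv1\bmod\fM\}$ lies in $\ker\eta$, and its components at $S$ consist of $n$-th powers.
\end{itemize}
A third condition is imposed in \S\ref{sec:cover}. By (M1) and Kronecker's theorem,
\begin{equation}\label{eq:real}
a\in K^\times\ \text{and}\ a/\bar a\in\cU_1\quad\Longrightarrow\quad a\in F^\times .
\end{equation}

\subsection{CM points}

Let $v\notin S$ be finite. Then $K/F$ is unramified at $v$ and $R_v\simeq M_2(\cO_{F,v})$. Let $x\in F_v^\times$ with $v(x)>0$. Since $x-b$ is a unit, it is the norm of a unit $z\in\cO_{K,v}^\times$. Multiplying $z$ by $t/\bar t$, with $t$ a unit, multiplies $(x,z)_v$ by $(x,t)_v^2$. Taking for $t$ a suitable power of $z$, we may arrange that
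\begin{equation}\label{eq:z}
z\bar z+b=x,\qquad(x,z)_v=1 .
\end{equation}

\begin{defn}
Let $x$ be a finite idele of $F$ that is integral and has component $1$ at $S$. Define $\gamma_x\in\widehat B^\times$ to have component $z+j$, with $z$ as in \eqref{eq:z}, at each $v$ with $v(x)>0$, and component $1$ elsewhere. For $a\in\cA$ put $\gamma_a=\gamma_{a^S}$, where $a^S$ is the finite idele obtained from $a$ by replacing its components at $S$ by $1$.
\end{defn}

By Hilbert's Theorem 90 for units, any other solution of \eqref{eq:z} is $zt/\bar t$ for a unit $t$ with $(x,t)_v=1$. Since $zt/\bar t+j=t(z+j)\bar t^{-1}$, the period $P(a)$ does not depend on the choice of $z$. The proof of Proposition~\ref{prop:unfold} shows that it depends only on the class of $a$ in $\cA$. As $\varphi$ is bounded, $P(a)\ll\Nm\fa^{1+\varepsilon}$.

\begin{lem}\label{lem:cosets}
Let $v\notin S$ be finite, and give $R_v^\times$ and $\cO_{K,v}^\times$ volume one. Choose one $x\in F_v^\times$ of each valuation $m\geqslant0$. Then the local elements $\gamma_x$ represent $K_v^\times\backslash B_v^\times/R_v^\times$, and
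\[
\mathrm{vol}\bigl(K_v^\times\backslash K_v^\times\gamma_xR_v^\times\bigr)=[\cO_{K,v}^\times:(\cO_{F,v}+x\cO_{K,v})^\times].
\]
\end{lem}

\begin{proof}
The double coset of $g$ is determined by the order $K_v\cap gR_vg^{-1}$; see \cite[\S3]{Gro88}. For $m>0$ and $t\in\cO_{K,v}$ we have
\[
(z+j)^{-1}t(z+j)=x^{-1}\bigl(tz\bar z+b\bar t+\bar z(t-\bar t)j\bigr).
\]
This lies in $R_v$ exactly when $t\equiv\bar t\pmod x$. So the order attached to $\gamma_x$ is $\cO_{F,v}+x\cO_{K,v}$, and both claims follow.
\end{proof}

\section{The metaplectic cover}\label{sec:cover}

\subsection{Kubota's cocycle}

Let $G=\GL_2$ over $K$, with upper triangular Borel subgroup $Q=AN$. We recall the cover of \cite{Kub} and \cite[\S0]{KP}. For a matrix $g$ over a field with bottom row $(c,d)$, put $X(g)=c$ if $c\neq0$ and $X(g)=d$ otherwise. Over $K_v$ we apply this rule componentwise. The group $\widetilde G_v$ consists of pairs $(g,\zeta)\in G(K_v)\times\mu_n$, multiplied using the cocycle
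\[
\sigma(g_1,g_2)=\left(\frac{X(g_1g_2)}{X(g_1)},\ \frac{X(g_1g_2)}{X(g_2)\det g_1}\right)_v .
\]

For $v\nmid n$ the cover splits over $G(\cO_{K,v})$ by $k\mapsto(k,\kappa(k))$. Here $\kappa(k)$ is the product of the symbols $(c,d/\det k)_w$ over those $w\mid v$ with $0<|c|_w<1$.

Let $\widetilde G_f$ be the resulting central extension of $G(\widehat K)$ by $\mu_n$, and put $\widetilde G_\bA=G(K_\infty)\times\widetilde G_f$. The map $g\mapsto\prod_v(g,1)$ is a homomorphism on $G(K)$, by the product formula, and also on $N(\widehat K)$. We use it to regard these groups as subgroups of the cover. It also gives a homomorphism
\[
\mathbf d:\widehat K^\times\to\widetilde G_f,\qquad\mathbf d(x)=\prod_v(\diag(x_v,1),1).
\]
The preimage $\widetilde A_f$ of $A(\widehat K)$ normalizes $N(\widehat K)$. Its commutators are products of Hilbert symbols of the diagonal entries.

\subsection{The splitting over $B^\times$}

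Embed $B$ in $M_2(K)$ by
\[
\alpha+\beta j\longmapsto\mat{\alpha}{\beta}{-b\bar\beta}{\bar\alpha}.
\]
Then $B^\times$ is the fixed group of $g\mapsto j\bar gj^{-1}$, where the bar acts on the entries, and $B^\times\cap Q(K)=K^\times$.

\begin{prop}\label{prop:split}
There is a continuous homomorphic section $\iota:B_\bA^\times\to\widetilde G_\bA$ with the following properties.
\begin{itemize}
\item[(i)] It agrees with the splittings above on $B^\times$, and on $R_v^\times$ for $v\notin S$.
\item[(ii)] For $t\in\widehat K^\times$ and $x\in\widehat F^\times$, we have $\iota(t)\,\mathbf d(x)=(x,t)\,\mathbf d(x)\,\iota(t)$.
\item[(iii)] We have $\iota(\gamma_x)\in N(\widehat K)\,\mathbf d(x)\prod_{v\notin S}G(\cO_{K,v})$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{eq:conj}, the map
\[
\vartheta(g,\zeta)=(j,1)(\bar g,\zeta^{-1})(j,1)^{-1}
\]
is a continuous automorphism of $\widetilde G_v$. On the fibre over an element of $B_v^\times$ it has the form $\zeta\mapsto\epsilon\zeta^{-1}$ for some $\epsilon\in\mu_n$. Since $n$ is odd, it has exactly one fixed point there. The fixed group of $\vartheta$ thus maps isomorphically onto $B_v^\times$, and we let $\iota$ be the inverse. At infinity we take the inclusion.

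For $v\notin S$ we have $j\in G(\cO_{K,v})$ and $\kappa(\bar k)=\kappa(k)^{-1}$, so $\vartheta$ preserves the lift of $G(\cO_{K,v})$. Hence $\vartheta$ acts on $\widetilde G_f$, where it also preserves the lift of $G(K)$. This proves (i).

For (ii), the cocycle and \eqref{eq:isotropic} give
\[
\sigma(\diag(t,\bar t),\diag(x,1))=1,\qquad
\sigma(\diag(x,1),\diag(t,\bar t))=(x,\bar t)_v=(x,t)_v^{-1}.
\]

Part (iii) is clear at the places with $v(x)=0$. At the others, put $\gamma=z+j$. Then
\[
\gamma=\mat z1{-b}{\bar z},\qquad\gamma j=j\bar\gamma=\mat{-b}z{-b\bar z}{-b}.
\]
We find $\sigma(j,\bar\gamma)=(\bar z,\bar z/b)_v=1$, since both entries are units. We also find $\sigma(\gamma,j)=(\bar z,\bar z/x)_v=1$, by \eqref{eq:isotropic} and \eqref{eq:z}. So $\vartheta$ fixes $(\gamma,1)$, and $\iota(\gamma)=(\gamma,1)$. Now write
\[
\gamma=\mat1{-z/b}01\mat x001k,\qquad k=\mat0{1/b}{-b}{\bar z}\in G(\cO_{K,v}).
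\]
Here $\kappa(k)=1$, and $\sigma(\diag(x,1),k)=(-b,x^{-1})_v=1$ by \eqref{eq:isotropic}. Finally $\sigma(u,g)=1$ for all $u\in N(K_v)$. This proves (iii).
\end{proof}

Let $\cU\subset G(\widehat\cO_K)$ be the principal congruence subgroup of level $\fM$. At $v\in S$ the cover splits over a compact open subgroup, and we fix such a splitting. Two continuous splittings over a closed subgroup agree near the identity. We may therefore take $\fM$ so divisible that:
\begin{itemize}
\item[(M3)] we have $b\mid\fM$, and $\varphi$ is right invariant under the set $V_S=\{1+\beta j:b\beta\in\fM\cO_{K,S}\}$; moreover, the fixed splitting is defined on $\cU_S$ and on $V_S$, agrees with $\iota$ on $V_S$ and on $B_S^\times\cap\cU_S$, and is given by $q\mapsto(q,1)$ on $Q(K_S)\cap\cU_S$.
\end{itemize}
From now on $\cU$ is regarded as a subgroup of $\widetilde G_f$, and $\cU_A$ denotes its diagonal subgroup.

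\subsection{Eisenstein series}

Identify $K_v$ with $\bC$ for each $v\mid\infty$. For $g\in G(K_\infty)$ with bottom rows $(c_v,d_v)$, put
\[
f_{\infty,s}(g)=\prod_{v\mid\infty}\left(\frac{|\det g_v|}{|c_v|^2+|d_v|^2}\right)^s\left(\frac{d_v}{\sqrt{|c_v|^2+|d_v|^2}}\right)^{k_v}.
\]
For $\delta=\diag(\delta_1,\delta_2)\in A(K)$, put $\psi(\delta)=\prod_{v\mid\infty}(\delta_{2,v}/|\delta_{2,v}|)^{k_v}$. Let $\Psi$ be a function on $\widetilde A_f$ such that
\begin{equation}\label{eq:Psi}
\Psi(\zeta\delta mu)=\zeta\,\psi(\delta)^{-1}\Psi(m)\qquad(\zeta\in\mu_n,\ \delta\in A(K),\ u\in\cU_A).
\end{equation}
Define a function $f_s$ on $\widetilde G_\bA$, supported on $G(K_\infty)\times N(\widehat K)\widetilde A_f\,\cU$, by
\[
f_s(g,\nu mu)=f_{\infty,s}(g)\,\Psi(m)\,|m_1/m_2|^{s/2}.
\]
Here $m$ lies over $\diag(m_1,m_2)$, and $|\cdot|$ is the idele norm of $K$. The function $f_s$ is left invariant under $Q(K)N(\bA_K)$. Kubota's Eisenstein series is
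\[
E(g,s)=\sum_{\gamma\in Q(K)\backslash G(K)}f_s(\gamma g).
\]

\begin{thm}[Kubota, Kazhdan--Patterson]\label{thm:KP}
The series $E(g,s)$ converges absolutely for $\re s>2$ and extends meromorphically to $\bC$. In the half-plane $\re s>1$ its only possible pole is a simple pole at $s=1+1/n$, which is absent if some $k_v\neq0$. In each region $1+\varepsilon\leqslant\re s\leqslant3$, $|\operatorname{Im}s|\geqslant1$, it grows at most polynomially in $s$, uniformly for $g$ in compact sets.
\end{thm}

\begin{proof}
See \cite{Kub}, \cite[\S II.1]{KP} and \cite[IV.1]{MW}. We explain how the statement follows in our normalization.

Decompose $\Psi$ under the central subgroup of $\widetilde A_f$ lying over the $n$-th powers. This writes $f_s$ as a finite sum of sections of principal series. The poles of $E$ are those of its constant term. For each summand, the intertwining operator in the constant term is a product of finitely many local operators, holomorphic for $\re s>1$, and a ratio
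\[
\frac{L^S(n(s-1),\xi)}{L^S(n(s-1)+1,\xi)}.
\]
Here $\xi$ is a unitary Hecke character of $K$ with archimedean components $(x/|x|)^{-nk_v}$. This gives the assertions about poles.

For the growth, multiply $f_s$ by a smooth cutoff in the height that equals $1$ high in the cusps and vanishes below a fixed large height. Let $E_0$ be the resulting incomplete Eisenstein series. Let $\Delta$ be the Casimir operator, which is self-adjoint and elliptic on each of the finitely many archimedean types involved. Its eigenvalue on $f_s$ is $\lambda(s)=[F:\bQ]\,s(2-s)+\lambda_0$ with $\lambda_0$ real.

The function $r_s=(\Delta-\lambda(s))E_0$ is supported in a fixed compact set modulo the centre, and its derivatives grow polynomially in $s$. Moreover $E=E_0-(\Delta-\lambda(s))^{-1}r_s$. In the stated region $|\operatorname{Im}\lambda(s)|\geqslant2\varepsilon$. The resolvent bound and elliptic regularity now give the claim.
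\end{proof}

\section{Proof of Theorem~A}

We first choose $\Psi$. Let $a_{0,S}$ be the finite idele equal to $a_0$ at $S$ and to $1$ elsewhere, and put $e=\mathbf d(a_{0,S})^{-1}$. By (M2), $e$ commutes with $\cU_A$.

\begin{lem}\label{lem:Psi}
There is a function $\Psi$ satisfying \eqref{eq:Psi}, supported on $\mu_nA(K)\,\iota(\widehat K^\times)\,\cU_Ae$, with $\Psi(\iota(t)e)=\eta(t)$ for $t\in\widehat K^\times$. It has the following properties.
\begin{itemize}
\item[(i)] For $a\in\cA$, we have $\Psi(\iota(t)\mathbf d(a^S))=\eta\chi_a(t)$.
\item[(ii)] Let $x\in\widehat F^\times$ be integral with component $1$ at $S$. Then $\Psi(\iota(t)\mathbf d(x))=0$ unless the ideal of $x$ equals $\fa$ for some $a\in\cA$.
\end{itemize}
\end{lem}

\begin{proof}
For existence, we must show that a relation $\zeta\delta\iota(t)u=\iota(t')$ implies $\zeta\psi(\delta)^{-1}\eta(t)=\eta(t')$. By Proposition~\ref{prop:split}(i) and (M3), we can write $\delta=\delta'\iota(\delta_1)$ and $u=\iota(u_1)u'$, where $\delta'\in A(K)$ and $u'\in\cU_A$ have first entry $1$.

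Comparing first entries gives $t'=\delta_1tu_1$. The value of $\eta$ on the finite idele $\delta_1$ is $\psi(\diag(\delta_1,\bar\delta_1))^{-1}$, and $\eta(u_1)=1$. It therefore suffices to prove that $\zeta=1$ and $\psi(\delta')=1$.

Comparing second entries gives $\delta'=u'^{-1}=\diag(1,\epsilon)$, for a unit $\epsilon\equiv1\pmod\fM$. The rational and compact lifts of this matrix coincide. By (M1) the unit $\epsilon$ is an $n$-th power, so the lift is central in $\widetilde A_f$. Hence $\zeta=1$. By \eqref{eq:real} we have $\epsilon\in F$. Since the $k_v$ are even, $\psi(\delta')=1$.

For (i), note that $\mathbf d(a^S)\in\mathbf d(a)\,\cU_Ae$. Proposition~\ref{prop:split}(ii) gives $\iota(t)\mathbf d(a)=\chi_a(t)\mathbf d(a)\iota(t)$. Since $\mathbf d(a)\in A(K)$ and $\psi(\mathbf d(a))=1$, the formula follows.

For (ii), apply the homomorphism $\diag(m_1,m_2)\mapsto m_1/\bar m_2$. If $\iota(t)\mathbf d(x)$ lies in the support of $\Psi$, then $xa_{0,S}\in a\,\cU_1$ for some $a\in K^\times$. By \eqref{eq:real}, $a\in F^\times$. Thus $a$ defines an element of $\cA$, and $\fa$ is the ideal of $x$.
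\end{proof}

Let $E$ be the Eisenstein series attached to this $\Psi$, and put $g_\infty=(\diag(1,\sqrt{|b_v|}))_{v\mid\infty}$. Write $[B]$ for the compact space $B^\times\bR_{>0}\backslash B_\bA^\times$.

\begin{prop}\label{prop:unfold}
There is a constant $c>0$ such that, for $\re s>2$,
\[
\int_{[B]}\varphi(h)\,E(\iota(h)g_\infty,s)\,dh=\frac{c\,|\Nm b|^{-s/2}}{\prod_{v\in\Sigma}(s+k_v/2-1)}\,D(s).
\]
\end{prop}

\begin{proof}
The bottom row identifies $Q(K)\backslash G(K)$ with $\mathbf P^1(K)$. Since $B$ is a division algebra, $B^\times$ acts transitively on this set, with stabilizer $K^\times$. By Proposition~\ref{prop:split}(i) and absolute convergence, the integral equals
\begin{equation}\label{eq:unfolded}
\int_{\bA_K^\times\backslash B_\bA^\times}\ \int_{K^\times\bR_{>0}\backslash\bA_K^\times}f_s(\iota(t)\iota(h)g_\infty)\,\varphi(th)\,dt\,dh .
\end{equation}
We evaluate the outer integral place by place.

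\emph{Places in $S$.} The integrand vanishes unless $h_S\in Q(K_S)\cU_S$. Inspecting the bottom row shows that this means $h_S\in K_S^\times V_S$. For $1+\beta j\in V_S$ we have
\[
1+\beta j=\mat1\beta01\mat{1+b\beta\bar\beta}0{-b\bar\beta}1\in N(K_S)\,\cU_S .
\]
By (M3), the same factorization holds in the cover. So these places contribute a positive constant, and we may take $h_S=1$.

\emph{Real places.} If $v\notin\Sigma$, then conjugation by $g_\infty$ carries $B_v^\times$ to $\bR_{>0}\mathrm{SU}(2)$. The local section is then constant on $B_v^\times$, with value $|b_v|^{-s/2}$.

If $v\in\Sigma$, the same conjugation carries $h_v$ to a matrix $\left(\begin{smallmatrix}\alpha&\beta\\\bar\beta&\bar\alpha\end{smallmatrix}\right)$. Under left translation by $K_v^\times$ the section transforms by $\eta_v$. Hence the integral over $t$ picks out the vector of weight $k_v$ in the discrete series. In that integral, translating $\varphi$ by $h_v$ therefore has the effect of multiplying it by the matrix coefficient of this vector.

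This coefficient is zero if $|\alpha|<|\beta|$, and equals $\bar\alpha^{-k_v}$ if $|\alpha|^2-|\beta|^2=1$. In the latter case write $|\alpha|^2+|\beta|^2=\cosh r$. The section is then $|b_v|^{-s/2}\bar\alpha^{k_v}(\cosh r)^{-s-k_v/2}$. Up to a positive constant, the contribution of $v$ is
\[
|b_v|^{-s/2}\int_0^\infty(\cosh r)^{-s-k_v/2}\sinh r\,dr=\frac{|b_v|^{-s/2}}{s+k_v/2-1}.
\]

\emph{Finite places outside $S$.} The integrand is right invariant under $R_v^\times$. By Lemma~\ref{lem:cosets} and Proposition~\ref{prop:split}(iii), what remains of \eqref{eq:unfolded} is
\begin{equation}\label{eq:ideals}
\sum_{\fa}h(\fa)\,\Nm\fa^{-s}\int_{K^\times\bR_{>0}\backslash\bA_K^\times}\eta(t_\infty)\,\Psi(\iota(t_f)\mathbf d(x))\,\varphi(t\gamma_x)\,dt .
\end{equation}
Here $\fa$ runs over the integral ideals of $F$ prime to $S$, and $x$ is any finite idele generating $\fa$ with component $1$ at $S$. Each term depends only on the double coset of $\gamma_x$, hence only on $\fa$.

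By Lemma~\ref{lem:Psi}(ii), only ideals coming from $\cA$ contribute. Each comes from exactly one element of $\cA$. Taking $x=a^S$ and using Lemma~\ref{lem:Psi}(i), we see that \eqref{eq:ideals} is a positive multiple of $D(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Since $[B]$ is compact, Proposition~\ref{prop:unfold} and Theorem~\ref{thm:KP} give the continuation of $D(s)$, the description of its poles, and (ii). They also show that $D(s)$ has polynomial growth for $1+\varepsilon\leqslant\re s\leqslant3$ and $|\operatorname{Im}s|\geqslant1$.

Let $\widetilde W(s)=\int_0^\infty W(x)x^{s-1}dx$, which decreases rapidly in vertical strips. The sum in (i) equals
\[
\frac1{2\pi i}\int_{\re s=3}D(s)\widetilde W(s)X^s\,ds .
\]
Moving the contour to $\re s=1+\varepsilon$, with $0<\varepsilon<1/n$, proves (i).
\end{proof}

\section{Proof of Theorem~B}

We now assume that $B$ is totally definite and ramified at a finite place $v_0$. Then $v_0\in S$ and $K_{v_0}$ is a field. Let $f_s$ and $E$ be attached to $\eta=1$, $a_0=1$ and a fixed admissible $\fM$. Let $\Theta$ be the residue of $E$ at $s=1+1/n$. Write $\mathcal G\subset\widetilde G_{v_0}$ for the preimage of $\SL_2(K_{v_0})$.

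\begin{lem}\label{lem:nonzero}
The integral of $\Theta(\iota(h)g_\infty)$ over $[B]$ is nonzero.
\end{lem}

\begin{proof}
Take $\varphi=1$. Then $P(a)=h(\fa)$ if $\chi_a$ is trivial, and $P(a)=0$ otherwise. So $D(s)$ has nonnegative coefficients.

Consider the terms $a=y^n$, with $y\in\cO_F$ and $y\equiv1\pmod\fM$. For these,
\[
h(\fa)\geqslant|\Nm y|^n\prod_{v\mid y}(1-\Nm v^{-1}).
\]
Their sum therefore diverges at $s=1+1/n$. By Landau's theorem, $D(s)$ has a real singularity at some $s\geqslant1+1/n$. By Theorem~A this is a pole at $1+1/n$. The lemma follows from Proposition~\ref{prop:unfold}.
\end{proof}

\begin{lem}\label{lem:span}
For every $g\in\mathcal G$ and every $\varphi$ as in \S1.2, the integral
\[
\int_{[B]}\varphi(h)\,\Theta(\iota(h)g_\infty g)\,dh
\]
is a finite linear combination of residues $\rho(\varphi',\eta,a_0,\fM')$, where each $\varphi'$ is a right translate of $\varphi$ by an element of $B_S^\times$.
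\end{lem}

\begin{proof}
Unfold as in \eqref{eq:unfolded}, with $f_s$ replaced by its right translate by $g$. As a function of $h_S$, the inner integral is right invariant under a fixed open subgroup. It is also compactly supported modulo $K_S^\times$. At $v_0$ this holds because $K_{v_0}^\times\backslash B_{v_0}^\times$ is compact, and at the other places of $S$ the support is unchanged.

The integral over $h_S$ is therefore a finite sum over elements $h_i$. For $m\in\widetilde A_f$, write
\[
f_s(1,m\,\iota(h_i)g)=q_i^s\,|m_1/m_2|^{s/2}\,\Psi_i(m),\qquad q_i>0.
\]
Each $\Psi_i$ satisfies \eqref{eq:Psi} for a sufficiently divisible $\fM'$ with support $S$. Up to an entire factor, the $i$-th summand is the series \eqref{eq:ideals} with $\Psi_i$ and $\varphi(\,\cdot\,h_i)$ in place of $\Psi$ and $\varphi$.

The quotient of $F_S^\times$ by the $S$-units and the elements congruent to $1$ modulo $\fM'$ is finite. Choose representatives $a_0\in F^\times$ for it. Since $S$ generates the class group, every integral ideal prime to $S$ comes from the set $\cA$ attached to $(a_0,\fM')$ for exactly one of these $a_0$. For $a$ in that set, the proof of Lemma~\ref{lem:Psi}(i) gives
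\[
\Psi_i(\iota(t)\mathbf d(a^S))=\chi_a(t)\,\Psi_i\bigl(\iota(t)\mathbf d(a_{0,S})^{-1}\bigr).
\]

The last factor is a function on the ray class group of $K$ modulo $\fM'$. Expand it in characters $\eta$. Those that are nontrivial on $\bA_F^\times$ contribute zero, and the others give series of the type in Theorem~A. Taking residues proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $\mathcal G_\bA\subset\widetilde G_\bA$ be the preimage of $\SL_2(\bA_K)$. Since the local groups $\SL_2(K_w)$ are perfect, $\mathcal G_\bA$ commutes with $\iota(\widehat F^\times)$. For $g\in\mathcal G_\bA\,\iota(B_\bA^\times)g_\infty$, the function $y\mapsto\Theta(\iota(y)g)$ factors through a fixed finite quotient of $F^\times\backslash\widehat F^\times$. Let $\theta(g)$ be its average.

The function $\theta$ is continuous and left invariant under $\SL_2(K)$. It is right invariant under an open subgroup of $\mathcal G$, and satisfies $\theta(\zeta g)=\zeta\theta(g)$ for $\zeta\in\mu_n$. By Lemma~\ref{lem:nonzero}, there is a point $x\in\iota(B_\bA^\times)g_\infty$ with $\theta(x)\neq0$.

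Suppose that only finitely many representations $\pi_1,\dots,\pi_r$ have the property in the theorem. By Lemma~\ref{lem:span}, for every $g\in\mathcal G$ the function $h\mapsto\theta(\iota(h)g_\infty g)$ lies in the sum of the $\pi_i$ and the one-dimensional automorphic representations.

The local components of the $\pi_i$ at $v_0$ are finite-dimensional. Hence one open subgroup $U_0$ of the norm-one group $B_{v_0}^1$ acts trivially on all these representations. This gives
\begin{equation}\label{eq:extra}
\theta(x\,\iota(h)g)=\theta(xg)\qquad(h\in U_0,\ g\in\mathcal G).
\end{equation}

Let $\varpi$ be a uniformizer of $K_{v_0}$, and let $m\in\mathcal G$ lie over $\diag(\varpi^{-n},\varpi^n)$. Let $Q_0$ be the lift of a small congruence subgroup of the upper triangular subgroup of $\SL_2(K_{v_0})$. We choose it so that $Q_0$ fixes $\theta$ on the right and $m^{-1}Q_0m\subset Q_0$.

Over $F_{v_0}$, the Lie algebras of $B^1_{v_0}$ and of the upper triangular subgroup have dimensions $3$ and $4$, and they meet in a line. They therefore span $\mathfrak{sl}_2(K_{v_0})$. So $\iota(U_0)Q_0$ contains an open neighbourhood $\Omega$ of $1$ in $\mathcal G$. By \eqref{eq:extra},
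\begin{equation}\label{eq:constant}
\theta(x\omega m^k)=\theta(xm^k)\qquad(\omega\in\Omega,\ k\geqslant0).
\end{equation}

Put $\Gamma=x^{-1}\SL_2(K)x$, a lattice in $\mathcal G_\bA$, and regard $\theta_x(g)=\theta(xg)$ as a function on $\Gamma\backslash\mathcal G_\bA$. Since $\mu_n\subset\mathcal G$, strong approximation shows that $\Gamma\mathcal G$ is dense in $\mathcal G_\bA$. Hence $\mathcal G$ acts ergodically on $\Gamma\backslash\mathcal G_\bA$. By the Howe--Moore theorem \cite{HM}, which holds equally for finite central extensions, the action of $m$ is mixing.

Take $g_1,g_2\in\mathcal G_\bA$. Let $\Omega'$ be a small neighbourhood of $1$ in the factors away from $v_0$, which commute with $\mathcal G$. For large $k$, the set $\Gamma\Omega\Omega'm^k=\Gamma\Omega m^k\Omega'$ meets any prescribed neighbourhoods of $g_1$ and $g_2$. Shrinking these neighbourhoods and $\Omega'$, we deduce from \eqref{eq:constant} and continuity that $\theta_x(g_1)=\theta_x(g_2)$.

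Thus $\theta_x$ is constant. This is impossible, since $\theta_x(\zeta)=\zeta\,\theta(x)$ for all $\zeta\in\mu_n$ and $\theta(x)\neq0$.
\end{proof}

\end{document}
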